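\documentclass[a4paper,12pt]{amsart}

\title{Star points and counting smooth hypersurfaces\\ of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
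\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Bx}{Box}

\begin{document}

\begin{abstract}
We count smooth hypersurfaces of degree $d$ in $\bP^{n-1}$ over $\Q$ up to projective equivalence, ordered by the size of the invariants of a minimal integral equation. For all $n,d\geq 3$ except the case of plane cubics, we prove an asymptotic formula with an explicit exponent. This exponent is always larger than the one predicted by a volume computation. The excess comes from a single locus in moduli: $100\%$ of the hypersurfaces have a rational point at which the tangent hyperplane section is a cone. Thus almost all plane quartics have a rational hyperflex, almost all cubic surfaces have a rational Eckardt point, and in each of these degrees and dimensions almost all hypersurfaces have a rational point. The proof combines a convexity estimate in the cusp of the space of lattices with a count of points in weighted affine spaces.
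\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

In arithmetic statistics, the number of objects of bounded height is usually governed by the volume of a region in the space of their defining equations. Elliptic curves over $\Q$ are the basic example. Each has a unique equation $y^2=x^3+a_4x+a_6$ with integer coefficients such that no prime satisfies both $p^4\mid a_4$ and $p^6\mid a_6$. The number of curves with $\max(|a_4|^{1/4},|a_6|^{1/6})\le B$ is
\[
\frac{4}{\zeta(10)}B^{10}+o(B^{10}),
\]
see \cite{Brumer}. For forms of higher degree or in more variables there is no such normal form. Jordan \cite{Jordan} proved that the nonsingular integral forms with given invariants fall into finitely many classes (see also \cite{BHC}). The classes with bounded invariants have been counted for binary cubics \cite{Davenport}, for binary quartics and ternary cubics \cite{BS1,BS2}, and for binary forms of any degree \cite{BY}. In each of these cases the suitably irreducible classes grow like $B^N$, where $N$ is the number of coefficients and the height is normalized to have degree one in the coefficients. We consider the remaining cases, which begin with plane quartics and cubic surfaces.

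\begin{center}
\textit{How many smooth hypersurfaces over $\Q$ have height at most $B$,\\ and what does a typical one look like?}
\end{center}

Throughout the paper we fix integers
\[
n\geq 3,\qquad d\geq 3,\qquad (n,d)\neq(3,3).
\]
Let $V$ be the space of forms of degree $d$ in $x_1,\dots,x_n$, of dimension $N=\binom{n+d-1}{d}$. A \emph{hypersurface} will mean a smooth hypersurface of degree $d$ in $\bP^{n-1}_\Q$, taken up to $\PGL_n(\Q)$. Its \emph{equations} are all the forms in $V(\Q)$ that define it in some system of coordinates. Choose homogeneous generators $J_1,\dots,J_m$ of the ring of $\SL_n$-invariants of $V$ and put
\begin{equation}\label{eq:theta}
\theta(f)=\max_i |J_i(f)|^{1/\deg J_i}.
\end{equation}
More generally, $\theta$ may be any function as in Definition \ref{def:theta}. The \emph{height} of a hypersurface $X$ is
\[
H(X)=\min\{\theta(f) : f\in V(\Z)\text{ is an equation of }X\}.
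\]
The minimum is attained on the equations of smallest absolute discriminant, so $H$ is the direct analogue of the height of an elliptic curve used above. Let $\cN(B)$ be the number of hypersurfaces with $H(X)\le B$.

\begin{thm}\label{thm:main}
There is a constant $\fc>0$ such that $\cN(B)\sim \fc B^{\alpha}$ as $B\to\infty$, where
\[
\alpha=\binom{n+d-1}{d}+\frac{n}{d(d-2)}\left(\binom{n+d-2}{d-1}-d(n-1)\right).
\]
The constant $\fc$ is a convergent sum of products of local densities (see Theorem \ref{thm:main-body}).
\end{thm}

The second summand of $\alpha$ is always positive, so the volume heuristic fails for every $(n,d)$ in our range. The reason is geometric. A point $P\in X$ is a \emph{star point} if the intersection of $X$ with its tangent hyperplane at $P$ is a cone with vertex $P$ \cite{CC}. On a plane curve this is a point where the tangent line has contact of order $d$, and on a cubic surface it is an Eckardt point. The cone is defined by a nonsingular form of degree $d$ in $n-2$ variables. We call a nonsingular rational form of this kind, taken up to scaling and $\GL_{n-2}(\Q)$, a \emph{base}. For $n=3$ there is exactly one base.

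\begin{thm}\label{thm:star}
Consider the hypersurfaces of height at most $B$, for $B\geq 2$.
\begin{enumerate}
\item There is $\delta>0$ such that all but $O(B^{\alpha-\delta})$ of them have a rational star point.
\item For every base $Y$ there is $\fc_Y>0$ such that $(\fc_Y+o(1))B^\alpha$ of them have a rational star point with base $Y$. Moreover $\fc=\sum_Y\fc_Y$.
\item There is a dense $\GL_n$-invariant Zariski open subset $\cU\subset V$ such that only $O(B^N(\log B)^{n-1})$ of them have their equations in $\cU$.
\end{enumerate}
\end{thm}

When forms are ordered by the size of their coefficients, Poonen and Voloch \cite{PV} conjecture that $0\%$ of them have a nontrivial rational zero if $d>n$. For the height $H$, which does not depend on the coordinates, the opposite is true.

\begin{cor}\label{cor:main}
The following statements hold.
\begin{enumerate}
\item Ordered by height, $100\%$ of hypersurfaces have a rational point. If $d=3$, then $100\%$ have a linear involution defined over $\Q$.
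\item The number of $\SL_n(\Z)$-classes of nonsingular forms $f\in V(\Z)$ with $\theta(f)\le B$ has order of magnitude $B^\alpha$.
\item Let $D=n(d-1)^{n-1}$. For large $Z$, the number of hypersurfaces that have an integral equation of absolute discriminant at most $Z$ is $\gg Z^{\alpha/D}$.
\end{enumerate}
\end{cor}

The first cases are as follows.

\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|c|}
\hline
Hypersurfaces & $(n,d)$ & $N$ & $\alpha$ & $\alpha/D$\\ \hline
plane quartics & $(3,4)$ & $15$ & $63/4$ & $7/12$\\ \hline
plane quintics & $(3,5)$ & $21$ & $22$ & $11/24$\\ \hline
cubic surfaces & $(4,3)$ & $20$ & $64/3$ & $2/3$\\ \hline
quartic surfaces & $(4,4)$ & $35$ & $39$ & $13/36$\\ \hline
cubic threefolds & $(5,3)$ & $35$ & $40$ & $1/2$\\ \hline
\end{tabular}
\end{center}

\medskip

To prove these results, we first identify the hypersurfaces with a marked rational star point of base $Y$, up to a finite group, with rational points of a weighted projective stack. On that stack $H$ is a product of local heights, and the weights give the exponent $\alpha$. The main task is to show that nothing else contributes. Reduction theory places every class of integral forms in a box whose shape is a vector $y\in\Z^n$. Smoothness confines $y$ to a polyhedral cone, and the logarithm of our bound for the contribution of $y$ is a convex function on this cone. We show that, at a given height, this function has a unique maximum, and that the corresponding box consists of forms with a star point. The decay away from the maximum controls the sum over $Y$ and the unbounded real regions. The resulting upper bound also supplies the tail estimate in the sieve for minimal equations.

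\subsection{Relation to other work}
Counting points of bounded height on moduli stacks is the subject of the conjectures of Ellenberg--Satriano--Zureick-Brown \cite{ESZB} and Darda--Yasuda \cite{DY}. In that language, Theorem \ref{thm:star} identifies the dominant accumulating locus in the moduli of hypersurfaces. To our knowledge, the order of magnitude of $\cN(B)$ was not known for any $(n,d)$ in our range. Minimal equations were studied by Koll\'ar \cite{Kollar} and Elsenhans--Stoll \cite{ES}, and plane quartics of small discriminant were tabulated by Sutherland \cite{Sutherland}. For the ordering by discriminant alone we obtain only the lower bound in Corollary \ref{cor:main}.

Several of our tools are known. The averaging in Section \ref{sec:cusp} is Bhargava's method \cite{Bhargava,BS1}. Orbits lying in the cusp of a coregular representation were counted by Shankar--Siad--Swaminathan--Tsimerman \cite{SSST}. The slices of Section \ref{sec:slice} are deformation spaces of negative weight in the sense of Pinkham \cite{Pinkham}. For plane quartics the slice is the family of type $E_6$, whose arithmetic is studied for example in \cite{Laga}. The count of weighted projective points by primitive vectors follows Brumer \cite{Brumer} and Deng \cite{Deng}.

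\subsection{Outline of the paper}
In Section \ref{sec:heights}, we write the height as a product of local heights. In Section \ref{sec:slice}, we parametrize hypersurfaces with a star point by weighted vectors. In Section \ref{sec:cusp}, we bound the number of classes of integral forms and show where they concentrate. In Section \ref{sec:count}, we count the weighted vectors and prove Theorems \ref{thm:main} and \ref{thm:star} and Corollary \ref{cor:main}.

\section{Heights of hypersurfaces}\label{sec:heights}

In this section, we collect the properties of $H$ that follow from the stability of smooth hypersurfaces. Implied constants may always depend on $n$, $d$ and $\theta$.

We write forms as $f=\sum_I a_Ix^I$ and put $(f\circ g)(x)=f(gx)$. A form is \emph{nonsingular} if its partial derivatives have no common zero other than the origin over an algebraic closure. In characteristic zero this is equivalent to the nonvanishing of the discriminant $\Delta$. The latter is an integral polynomial of degree $D$ in the $a_I$, and
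\[
\Delta(cf\circ g)=c^D\det(g)^{dD/n}\Delta(f).
\]
We use the following result of Mumford.

\begin{thm}[{\cite[Prop.~4.2 and Cor.~2.5]{GIT}}]\label{thm:stable}
In characteristic zero, a nonsingular form of degree $d\geq 3$ has a closed $\SL_n$-orbit and a finite stabilizer. The group $\PGL_n$ acts properly on the nonsingular locus of $\bP(V)$.
\end{thm}

\subsection{The infinite place}

\begin{defn}\label{def:theta}
An \emph{archimedean height} is a continuous function $\theta\colon V(\R)\to\R_{\geq0}$ such that
\[
\theta(cf\circ g)=|c|\,|\det g|^{d/n}\,\theta(f)\qquad (c\in\R^\times,\ g\in\GL_n(\R)),
\]
and such that $\theta(f)>0$ whenever some homogeneous $\SL_n$-invariant of positive degree is nonzero at $f$.
\end{defn}

The function \eqref{eq:theta} is an example. We fix an archimedean height $\theta$ from now on. The ratio $\theta/|\Delta|^{1/D}$ is the same for all equations of a hypersurface, so the minimum defining $H(X)$ exists.

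\begin{lem}\label{lem:compact}
There is a compact set $\Omega\subset V(\R)$ such that the $\SL_n(\R)$-orbit of every nonsingular $f\in V(\R)$ with $\theta(f)\le B$ meets $B\Omega$. In particular $|\Delta(f)|\ll\theta(f)^D$.
\end{lem}

\begin{proof}
Give $V(\C)$ the $\mathrm{U}(n)$-invariant Hermitian product for which the monomials are orthogonal and $\|x^I\|^2=I!$. Let $\cM$ be the closed cone of those $v\in V(\R)$ with $\langle A\cdot v,v\rangle=0$ for all $A\in\mathfrak{sl}_n(\R)$. By linearity the same holds for all $A\in\mathfrak{sl}_n(\C)$, so $v$ is a critical point of the norm on its $\SL_n(\C)$-orbit. By the Kempf--Ness theorem \cite{KN}, such an orbit is closed. If $v\neq0$, it is therefore separated from $0$ by an invariant, and $\theta(v)>0$. Compactness of the unit sphere of $\cM$ gives $\|v\|\ll\theta(v)$ on $\cM$.

If $f$ is nonsingular, the map $g\mapsto f\circ g$ is proper on $\SL_n(\C)$ by Theorem \ref{thm:stable}. Hence the norm attains a minimum on the $\SL_n(\R)$-orbit of $f$, at a point of $\cM$. We may take $\Omega$ to be a ball.
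\end{proof}

\subsection{The finite places}

Let $\|f\|_p=\max_I|a_I|_p$. The \emph{local height} of a nonsingular form $f\in V(\Q_p)$ is
\[
h_p(f)=\inf_{g\in\GL_n(\Q_p)}\frac{\|f\circ g\|_p}{|\det g|_p^{d/n}}.
\]

\begin{prop}\label{prop:local}
The local heights have the following properties.
\begin{enumerate}
\item The infimum is attained, lies in $p^{\frac1n\Z}$, and is at least $|\Delta(f)|_p^{1/D}$. If $f\in V(\Z_p)$, then either $h_p(f)=1$ or $h_p(f)\le p^{-1/n}$.
\item The function $h_p$ is locally constant on the nonsingular locus of $V(\Z_p)$.
\item For every equation $f$ of a hypersurface $X$ we have $H(X)=\theta(f)\prod_ph_p(f)$.
\end{enumerate}
\end{prop}

\begin{proof}
The ratio in the definition lies in $p^{\frac1n\Z}$. It is at least $|\Delta(f)|_p^{1/D}$ because $|\Delta(f\circ g)|_p\le\|f\circ g\|_p^D$. Taking $g=1$ shows that $h_p(f)\le1$ for integral $f$. This proves (1).

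For (2), fix $\epsilon>0$ and let $\cK$ be the compact open set of $f\in V(\Z_p)$ with $|\Delta(f)|_p\geq\epsilon$. Suppose that $f\in\cK$ and that the ratio for $g$ is at most $1$. Then a scalar multiple of $f\circ g$ of norm $1$ again lies in $\cK$. A proper morphism induces a proper map on $\Q_p$-points, so by Theorem \ref{thm:stable} all such $g$ lie in a fixed compact subset of $\PGL_n(\Q_p)$. They therefore lie in finitely many cosets $g\,\Q_p^\times\GL_n(\Z_p)$. The ratio depends only on the coset. Thus on $\cK$ the function $h_p$ is a minimum of finitely many locally constant functions.

For (3), note that $h_p(f)=1$ for almost all $p$ by (1), and that $h_p(cf\circ g)=|c|_p|\det g|_p^{d/n}h_p(f)$. By the product formula, $\theta(f)\prod_ph_p(f)$ does not depend on the equation $f$. It is at most $H(X)$, since $h_p\le1$ on integral forms. Now choose a minimizing $g_p$ for each $p$, with $g_p=1$ for almost all $p$. Let the columns of $g\in\GL_n(\Q)$ be a basis of the lattice whose completions are the $g_p\Z_p^n$. The multiple $f'$ of $f\circ g$ with coprime integer coefficients has $h_p(f')=1$ for all $p$. So the product equals $\theta(f')$, which is at least $H(X)$.
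\end{proof}

\section{Correspondence between star points and weighted vectors}\label{sec:slice}

In this section, we parametrize the hypersurfaces with a rational star point of given base, and we determine how many parameters give the same hypersurface.

\subsection{Weights}

Define the weight of the monomial $x^I$ by
\[
\wt(I)=(d-1)I_n-I_1 .
\]
Put $t_\lambda=\diag(\lambda^{-1},1,\dots,1,\lambda^{d-1})$ and $\lambda*f=f\circ t_\lambda$. This action of $\Gm$ multiplies $a_I$ by $\lambda^{\wt(I)}$, and
\begin{equation}\label{eq:scaling}
\theta(\lambda*f)=|\lambda|^{d(d-2)/n}\,\theta(f).
\end{equation}
Let $P_0=(1:0:\dots:0)$. The monomials of negative weight are those that involve $x_1$ but not $x_n$. The forms of weight zero are those of the shape
\begin{equation}\label{eq:weightzero}
a\,x_1^{d-1}x_n+F(x_2,\dots,x_{n-1}).
\end{equation}
The monomials of positive weight span the space
\[
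V_+=\{x_nG:\ \deg G=d-1,\ G(P_0)=0\}.
\]

A nonsingular form $f$ has a star point at $P_0$ with tangent hyperplane $x_n=0$ if and only if it has no terms of negative weight. In that case its part \eqref{eq:weightzero} of weight zero has $a\ne0$, because $P_0$ is a smooth point. Moreover $F$ is nonsingular. Indeed, suppose that $\nabla F(\xi)=0$ with $\xi\neq0$. Then $\partial_1f,\dots,\partial_{n-1}f$ vanish on the line joining $P_0$ to $(0:\xi:0)$, and $\partial_nf$ has a zero on that line. The class of $F$ is the base of the star point.

The following numbers appear both here and in Section \ref{sec:cusp}. For $m\geq1$ put
\[
\kappa(m)=\binom{m+d-1}{d-1}-dm,\qquad \kappa=\kappa(n-1).
\]
The binomial coefficient equals $\frac dm\binom{m+d-1}{d}$. It is thus the sum of the exponents of $x_1$ over all monomials of degree $d$ in $x_1,\dots,x_m$.

\begin{lem}\label{lem:kappa}
We have $0\le\kappa(m)<\kappa$ for $1\le m\le n-2$. In particular $\kappa>0$.
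\end{lem}

\begin{proof}
We have $\kappa(1)=0$ and $\kappa(m+1)-\kappa(m)=\binom{m+d-1}{d-2}-d$. This difference is strictly increasing in $m$ and equals $d(d-3)/2$ for $m=1$. So it is nonnegative, and it vanishes only for $(m,d)=(1,3)$. Since $(n,d)\neq(3,3)$, it is positive for $m=n-2$.
\end{proof}

We set
\begin{equation}\label{eq:T}
T=B^{n/(d(d-2))},\qquad k=\frac{d(d-2)}{n}N+\kappa,\qquad\text{so that}\qquad T^k=B^NT^\kappa=B^\alpha .
\end{equation}
Note that $k\geq3$.

\subsection{The slice}

For each base $Y$, fix a form $F_Y(x_2,\dots,x_{n-1})$ with integer coefficients that represents it, and put
\[
f_Y=x_1^{d-1}x_n+F_Y .
\]
The stabilizer in $\GL_n$ of the point $P_0$ and the hyperplane $x_n=0$ consists of the block upper triangular matrices with blocks of sizes $1,n-2,1$. Let $U$ be its unipotent radical. An element of $U$ changes each monomial by terms of higher weight, so $U$ preserves $f_Y+V_+$. The tangent space at $f_Y$ to its $U$-orbit is spanned by
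\begin{equation}\label{eq:tangent}
x_1^{d-2}x_jx_n\quad(2\le j\le n),\qquad x_n\,\partial_jF_Y\quad(2\le j\le n-1).
\end{equation}
These $2n-3=\dim U$ forms are linearly independent because $F_Y$ is nonsingular.

Let $L_Y$ be the group of transformations $f\mapsto cf\circ\ell$ that fix $f_Y$, where $c\in\Q^\times$ and $\ell\in\GL_n(\Q)$ is block diagonal. It preserves weights and the span of \eqref{eq:tangent}. The transformations whose middle block is scalar are exactly the $\lambda*$ with $\lambda\in\Q^\times$. Hence $L_Y/\Q^\times$ embeds in the stabilizer of $[F_Y]$ in $\PGL_{n-2}$. This stabilizer is finite, by Theorem \ref{thm:stable} if $n\geq5$ and trivially if $n\le4$.

On each weight space $\Q^\times$ acts by scalars. We can therefore average a projection over $L_Y/\Q^\times$ to obtain a graded $L_Y$-stable complement
\[
W=W_Y\subset V_+
\]
to the span of \eqref{eq:tangent}, defined over $\Q$. Put $W(\Z)=W\cap V(\Z)$. This lattice has a basis of vectors that are homogeneous for $\wt$.

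\begin{prop}\label{prop:slice}
Let $Y$ be a base.
\begin{enumerate}
\item The map $U\times W\to V_+$ given by $(u,w)\mapsto(f_Y+w)\circ u-f_Y$ is an isomorphism over $\Q$. The resulting projection $V_+\to W$ is $\Gm$-equivariant.
\item The weights of $W$, counted with multiplicity, add up to $k$.
\item The polynomial $\Delta(f_Y+w)$ is not identically zero on $W$.
\item The map $w\mapsto(\{f_Y+w=0\},P_0)$ induces a bijection from the set of $L_Y$-orbits of $w\in W(\Q)$ with $\Delta(f_Y+w)\neq0$ to the set of $\PGL_n(\Q)$-classes of smooth hypersurfaces with a marked rational star point of base $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Gm$ act on $U$ by $u\mapsto t_\lambda^{-1}ut_\lambda$. The matrix entries $u_{1j}$ and $u_{jn}$ for $2\le j\le n-1$ have weights $1$ and $d-1$, and $u_{1n}$ has weight $d$. The map in (1) is an equivariant map between affine spaces with positive weights, and its linear part is invertible. Its nonlinear terms of any given weight involve only coordinates of smaller weight. It can therefore be inverted by induction on the weight, which proves (1).

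The weights of $V$ add up to $(d-2)dN/n$, and the negative ones add up to $-\binom{n+d-2}{d-1}$. The weights of $U$ add up to $d(n-1)$. This gives (2). The form $f_Y+x_n^d$ is nonsingular, so (3) follows from (1).

For (4), take a hypersurface with a marked rational star point of base $Y$. Move the point to $P_0$ and its tangent hyperplane to $x_n=0$. A scaling and a block diagonal substitution turn the part of weight zero into $f_Y$. By (1), an element of $U(\Q)$ then moves the equation into $f_Y+W$. So the map is surjective. An equivalence between the pairs given by $w$ and $w'$ preserves $P_0$ and its tangent hyperplane. It thus has the form $f_Y+w'=c(f_Y+w)\circ\ell u$ with $\ell$ block diagonal and $u\in U$. Comparing the parts of weight zero shows that $(c,\ell)$ defines an element of $L_Y$. By (1), this element takes $w$ to $w'$. The converse is clear.
\end{proof}

\begin{exmp}
For plane quartics the weights of $W$ are $2,5,6,8,9,12$, so $k=42$ and $T=B^{3/8}$. For cubic surfaces they are $2,4,4,6$, so $k=16$ and $T=B^{4/3}$. These slices are the versal deformations of singularities of types $E_6$ and $D_4$.
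\end{exmp}

\subsection{Primitive and general vectors}

A vector in $W(\Z_p)$ is \emph{primitive} if it does not lie in $p*W(\Z_p)$. The primitive vectors form a set $W(\Z_p)^{\mathrm{prim}}$ of measure $1-p^{-k}$. A vector in $W(\Z)$ is primitive if it is primitive at every prime. Each $\Q_{>0}$-orbit in $W(\Q)\smallsetminus\{0\}$ contains exactly one primitive vector.

Let $\overline L_Y$ be the image of $L_Y$ in $\GL(W)$, and let $\nu_Y=[\overline L_Y:\Q_{>0}]$, which is finite. We say that $w\in W(\Q)$ \emph{represents} $X$ if $f_Y+w$ is an equation of $X$.

\begin{defn}
A vector $w\in W(\Q)$ is \emph{general} if $f_Y+w$ is nonsingular, $P_0$ is its only star point over $\overline\Q$, and $w$ has trivial stabilizer in $\overline L_Y$.
\end{defn}

\begin{lem}\label{lem:general}
Let $Y$ be a base.
\begin{enumerate}
\item Every hypersurface is represented by $O_Y(1)$ primitive vectors of $W_Y$.
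\item A hypersurface represented by a general vector of $W_Y$ is represented by exactly $\nu_Y$ primitive vectors of $W_Y$, and by no vector of $W_{Y'}$ for $Y'\neq Y$.
\item The vectors that are not general lie in a proper Zariski closed subset of $W_Y$.
\end{enumerate}
\end{lem}

\begin{proof}
A smooth hypersurface has finitely many star points (see also \cite{CC}). Indeed, its Gauss map is finite, since it pulls $\mathcal O(1)$ back to $\mathcal O(d-1)$. Near a star point the hypersurface is the graph of a function vanishing to order $d\geq3$, so the differential of the Gauss map is zero there. In characteristic zero, a curve of star points would therefore be contracted. Pairs consisting of a nonsingular form and a star point form a constructible set, so the number of star points is bounded in terms of $n$ and $d$. Parts (1) and (2) now follow from Proposition \ref{prop:slice}(4).

For (3), we first consider stabilizers. Write the elements of $\overline L_Y$ as $\lambda^{-1}\ell$, where $\lambda\in\Q_{>0}$ and $\ell$ runs over a finite set of coset representatives. If $\lambda^{-1}\ell$ fixes a nonzero vector, then $\lambda^j$ is an eigenvalue of $\ell$ for some weight $j$ of $W$. This leaves finitely many $\lambda$. So the vectors with nontrivial stabilizer lie in finitely many proper subspaces.

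It remains to consider second star points. By Proposition \ref{prop:slice}(1), it is enough to show that the nonsingular $f\in f_Y+V_+$ with a star point $Q\neq P_0$ are not Zariski dense. Let $\Pi$ be the tangent hyperplane at $Q$. For a fixed flag $Q\in\Pi$, the condition that $f|_\Pi$ vanish to order $d$ at $Q$ is affine linear. If it has solutions, their codimension is the rank $\varrho$ of the map
\[
V_+\longrightarrow \mathcal O_\Pi(d)\otimes\mathcal O_{\Pi,Q}/\mathfrak m_Q^d .
\]
We divide the possible flags into three families and check that $\varrho$ exceeds the dimension of each. We use that a nonzero form of degree $j$ on $\Pi$ vanishes to order at most $j$ at $Q$.

Suppose first that $x_n(Q)\neq0$. If $P_0\notin\Pi$, then $\varrho=\binom{n+d-3}{d-1}$ and the flags form a family of dimension $2n-3$. If $P_0\in\Pi$, both numbers drop by one. For $n=3$ we have $\binom{n+d-3}{d-1}=d>3$. For $n\geq4$ we have $\binom{n+d-3}{d-1}\geq\binom n2>2n-3$.

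Suppose next that $x_n(Q)=0$. Then $Q$ is a smooth point of the cone $x_n=F_Y=0$, which has dimension $n-3$. The hyperplane $\Pi$ contains the tangent space of this cone at $Q$ and is different from $x_n=0$. So these flags form a family of dimension at most $n-2$. Choose a linear form $l$ that vanishes at $P_0$ but not at $Q$. For $G$ of degree $d-2$ with $G|_\Pi\neq0$, the form $x_nlG\in V_+$ vanishes on $\Pi$ to order less than $d$ at $Q$. Hence $\varrho\geq\binom{n+d-4}{d-2}\geq n-1$.
\end{proof}

\section{Integral forms in the cusp}\label{sec:cusp}

In this section, we show that almost all classes of nonsingular integral forms have the shape studied in Section \ref{sec:slice}. Let $\Gamma=\SL_n(\Z)$, let $B\geq2$, and let $\Sigma(B)$ be the set of nonsingular $f\in V(\Z)$ with $\theta(f)\le B$. The main result of the section is the following.

\begin{thm}\label{thm:cusp}
There is $\delta_0>0$ for which the following statements hold.
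\begin{enumerate}
\item The set $\Sigma(B)$ consists of $O(B^\alpha)$ orbits of $\Gamma$. In particular $\cN(B)\ll B^\alpha$.
\item Uniformly for $R\geq1$, all but $O(B^\alpha R^{-\delta_0})$ of these orbits contain a form with
\begin{equation}\label{eq:reduced}
|a_I|\le R\,T^{\wt(I)}\qquad\text{for all }I.
\end{equation}
\item There is a dense $\GL_n$-invariant Zariski open subset $\cU\subset V$ such that $\Sigma(B)\cap\cU$ consists of $O(B^N(\log B)^{n-1})$ orbits of $\Gamma$.
\end{enumerate}
\end{thm}

\subsection{Averaging over a Siegel set}

For $y\in\R^n$ with $y_1\le\dots\le y_n$, put
\[
\sigma(y)=\sum_iy_i,\qquad\rho(y)=\sum_{i<j}(y_j-y_i),
\]
and let $\Bx(y)$ be the set of $f\in V(\Z)$ with $|a_I|\le2^{\langle I,y\rangle}$ for all $I$. Note that $a_I=0$ on $\Bx(y)$ whenever $\langle I,y\rangle<0$.

\begin{lem}\label{lem:average}
For every $\Gamma$-invariant subset $\Sigma\subset\Sigma(B)$ we have
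\[
\#(\Sigma/\Gamma)\ll\sum_y2^{-\rho(y)}\,\#\bigl(\Sigma\cap\Bx(y)\bigr),
\]
where $y$ runs over the nondecreasing vectors in $\Z^n$ with $\sigma(y)=\frac nd\log_2B+O(1)$. The implied constants do not depend on $\Sigma$ or $B$.
\end{lem}

\begin{proof}
Let $G=\SL_n(\R)$. Let $\omega\subset G$ be a compact neighbourhood of the identity and put $\Omega'=\Omega\circ\omega$, with $\Omega$ as in Lemma \ref{lem:compact}. For $f\in\Sigma$, the set of $g\in G$ with $f\circ g^{-1}\in B\Omega'$ has Haar measure at least $\vol(\omega)$. The stabilizer of $f$ in $\Gamma$ is finite, and the finite subgroups of $\Gamma$ have bounded order. Unfolding gives
\[
\#(\Sigma/\Gamma)\ll\int_{G/\Gamma}\#\{f\in\Sigma: f\circ g^{-1}\in B\Omega'\}\,dg .
\]

We have $G=\mathfrak S\Gamma$ for the Siegel set $\mathfrak S$ of \cite[\S1]{Borel}. It consists of the products $g=otu$, where $o\in\mathrm{SO}_n$, the matrix $t=\diag(t_1,\dots,t_n)\in G$ has positive entries with $t_i\le\frac2{\sqrt3}t_{i+1}$, and $u$ is upper unitriangular with off-diagonal entries in $[-\frac12,\frac12]$. In these coordinates $dg=\prod_{i<j}(t_i/t_j)\,do\,d^\times t\,du$.

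On $\mathfrak S$ the matrix $gt^{-1}=o\,(tut^{-1})$ is bounded. So there is a constant $C$ such that $f\circ g^{-1}\in B\Omega'$ implies $|a_I|\le CBt^I$ for all $I$. Let $y_i$ be the least integer with $2^{y_i}\geq(CB)^{1/d}\max_{j\le i}t_j$. Then $y$ is nondecreasing, $f\in\Bx(y)$, and $2^{y_i}\asymp B^{1/d}t_i$. In particular $\sigma(y)=\frac nd\log_2B+O(1)$. The part of $\mathfrak S$ that gives a fixed $y$ has measure $O(2^{-\rho(y)})$, and the lemma follows.
\end{proof}

Write $z^-=\max(-z,0)$ and define the \emph{excess} of $y$ by
\[
e(y)=\sum_I\langle I,y\rangle^--\rho(y).
\]
Since $\sum_I\langle I,y\rangle=\frac{dN}{n}\sigma(y)$, each $y$ occurring in Lemma \ref{lem:average} satisfies
\begin{equation}\label{eq:box}
2^{-\rho(y)}\,\#\Bx(y)\ll B^N\,2^{e(y)} .
\end{equation}

\subsection{The cone of smooth shapes}

Let $\cC$ be the cone of $y\in\R^n$ such that
\[
y_1\le\dots\le y_n\qquad\text{and}\qquad(d-1)y_j+y_{n+1-j}\geq0\quad\text{for }1\le j\le n .
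\]
Inequalities of this kind are standard in the study of the stability of hypersurfaces; compare \cite{Benoist}.

\begin{lem}\label{lem:cone}
If $y$ is nondecreasing and $\Bx(y)$ contains a nonsingular form, then $y\in\cC$.
\end{lem}

\begin{proof}
Suppose that $(d-1)y_j+y_{n+1-j}<0$ and let $f\in\Bx(y)$. For $i\le n+1-j$, the form $f$ contains no product of $x_i$ with a monomial of degree $d-1$ in $x_1,\dots,x_j$. So for these $i$ the derivative $\partial_if$ vanishes on the subspace $\bP^{j-1}$ given by $x_{j+1}=\dots=x_n=0$. The other $j-1$ partial derivatives have a common zero on $\bP^{j-1}$ over $\overline\Q$. Hence $f$ is singular.
\end{proof}

Let $y^*=(-1,0,\dots,0,d-1)$, so that $\langle I,y^*\rangle=\wt(I)$ and $\sigma(y^*)=d-2$. The next proposition singles out this direction. We use the maximum norm on $\R^n$.

\begin{prop}\label{prop:convex}
We have $\|y\|\ll\sigma(y)$ on $\cC$. Moreover, there is $\eta>0$ such that for all $y\in\cC$,
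\[
e(y)\le\frac{\kappa}{d-2}\,\sigma(y)-\eta\,\Bigl\|y-\frac{\sigma(y)}{d-2}\,y^*\Bigr\| .
\]
\end{prop}

\begin{proof}
For integers $0\le r\le s$ with $s\geq1$ and $b=n-r-s\geq0$, put
\[
y^{r,s}=(\underbrace{-1,\dots,-1}_{r},\underbrace{0,\dots,0}_{b},\underbrace{d-1,\dots,d-1}_{s}).
\]
Thus $y^{1,1}=y^*$. Given $y\in\cC$ and $z>0$, let $r(z)$ be the number of $i$ with $y_i<-z$, and let $s(z)$ be the number of $i$ with $y_i>(d-1)z$. The inequalities defining $\cC$ give $r(z)\le s(z)$. With the convention $y^{0,0}=0$, we have $y=\int_0^\infty y^{r(z),s(z)}\,dz$. Hence
\[
y=\sum_{r,s}\lambda_{r,s}\,y^{r,s}\qquad\text{with all }\lambda_{r,s}\geq0 .
\]
Each $\sigma(y^{r,s})=s(d-1)-r$ is positive, which proves the first assertion.

We claim that
\begin{equation}\label{eq:rays}
e(y^{r,s})\le\frac{\kappa}{d-2}\,\sigma(y^{r,s}),\qquad\text{with equality only for }(r,s)=(1,1).
\end{equation}
If $r=0$, the left side is at most $0$ and the right side is positive. Suppose that $r\geq1$, and put $m=r+b=n-s$. A monomial that involves one of the last $s$ variables has $\langle I,y^{r,s}\rangle\geq0$. For all other monomials $\langle I,y^{r,s}\rangle=-(I_1+\dots+I_r)$. Therefore
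\[
e(y^{r,s})=r\binom{m+d-1}{d-1}-\bigl(rb+rsd+bs(d-1)\bigr).
\]
Since $s\geq r$, the expression in parentheses is at least $rdm$, with equality if $r=s$. So $e(y^{r,s})\le r\kappa(m)$, and $e(y^{1,1})=\kappa$. On the other hand $\sigma(y^{r,s})\geq r(d-2)$. If $(r,s)\neq(1,1)$, then $s\geq2$ and $\kappa(m)<\kappa$ by Lemma \ref{lem:kappa}. This proves \eqref{eq:rays}.

The function $\rho$ is linear, so $e$ is subadditive and positively homogeneous. It follows from \eqref{eq:rays} that
\[
\frac{\kappa}{d-2}\,\sigma(y)-e(y)\gg\sum_{(r,s)\neq(1,1)}\lambda_{r,s}.
\]
The linear map $y\mapsto y-\sigma(y)y^*/(d-2)$ kills $y^{1,1}$. The norm of its value at $y$ is therefore bounded by a constant times the same sum.
\end{proof}

For part (3) of the theorem we also need to know that positive excess occurs only on special loci. Let $V_y$ be the span of the monomials with $\langle I,y\rangle\geq0$.

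\begin{lem}\label{lem:dense}
If $y$ is nondecreasing and $V_y\circ\GL_n$ is Zariski dense in $V$, then $e(y)\le0$.
\end{lem}

\begin{proof}
By generic smoothness and equivariance, there is $f\in V_y(\C)$ such that the forms $x_i\partial_jf$ span $V/V_y$. Each monomial $x^I$ of $x_i\partial_jf$ has $\langle I,y\rangle\geq y_i-y_j$, so only the pairs $i<j$ contribute. Consider the matrix of coefficients of these forms in the monomial basis of $V/V_y$. A nonzero term in a nonzero maximal minor gives an injection $I\mapsto(i,j)$ from the monomials with $\langle I,y\rangle<0$ to the pairs $i<j$, such that $\langle I,y\rangle^-\le y_j-y_i$. Summing over $I$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cusp}]
Put $\tau=\log_2T$. The vectors $y$ in Lemma \ref{lem:average} have $\sigma(y)=(d-2)\tau+O(1)$. By Lemma \ref{lem:cone}, only those in $\cC$ contribute. For these, \eqref{eq:box}, Proposition \ref{prop:convex} and \eqref{eq:T} give
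\[
2^{-\rho(y)}\,\#\Bx(y)\ll B^NT^\kappa\,2^{-\eta\|y-\tau y^*\|}=B^\alpha\,2^{-\eta\|y-\tau y^*\|}.
\]
Summing over $y\in\Z^n$ proves (1).

For (2), let $\Sigma$ be the union of the orbits that contain no form satisfying \eqref{eq:reduced}. If $\|y-\tau y^*\|\le\frac1d\log_2R$, then every form in $\Bx(y)$ satisfies \eqref{eq:reduced}, so $\Sigma\cap\Bx(y)$ is empty. The other $y$ contribute $O(B^\alpha R^{-\eta/(2d)})$.

For (3), note that there are only finitely many subspaces $V_y$. Let $\cU$ be the complement of the Zariski closures of those sets $V_y\circ\GL_n$ that are not dense. If $\Bx(y)$ meets $\cU$, then $e(y)\le0$ by Lemma \ref{lem:dense}, so $y$ contributes $O(B^N)$ by \eqref{eq:box}. Since $\|y\|\ll\sigma(y)$ on $\cC$, there are $O((\log B)^{n-1})$ vectors $y$ to consider.
\end{proof}

\section{Enumeration of hypersurfaces of bounded height}\label{sec:count}

In this section, we combine the parametrization of Section \ref{sec:slice} with Theorem \ref{thm:cusp}. We normalize Haar measures so that $W_Y(\Z)$ has covolume $1$ in $W_Y(\R)$ and $W_Y(\Z_p)$ has measure $1$. For each base $Y$, put
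\[
\fc_Y=\frac1{\nu_Y}\,\vol\{w\in W_Y(\R):\theta(f_Y+w)\le1\}\;\prod_p\int_{W_Y(\Z_p)^{\mathrm{prim}}}h_p(f_Y+w)^{-\alpha}\,dw .
\]
The volume is positive by \eqref{eq:scaling}, and the factor at $p$ is at least $1-p^{-k}$. So $\fc_Y$ is a well defined element of $(0,\infty]$. Its finiteness is part of the following theorem, which contains Theorem \ref{thm:main}.

\begin{thm}\label{thm:main-body}
The sum $\fc=\sum_Y\fc_Y$ over all bases is finite, and $\cN(B)\sim\fc B^\alpha$.
\end{thm}

\subsection{Counting weighted vectors in a box}

For $v=\sum a_Ix^I\in V_+(\R)$, put $|v|=\max_I|a_I|^{1/\wt(I)}$, so that $|\lambda*v|=|\lambda|\,|v|$. By Proposition \ref{prop:slice}(2), for $Z\geq1$ there are $O_Y(Z^k)$ vectors $w\in W_Y(\Z)$ with $|w|\le Z$. All weights are at least $1$, so a fixed proper Zariski closed subset contains only $O(Z^{k-1})$ of them. By Lemma \ref{lem:general}(3), this applies to the vectors that are not general.

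Let $\cN_Y(B,R)$ be the number of primitive $w\in W_Y(\Z)$ with $|w|\le RT$ that represent a hypersurface of height at most $B$.

\begin{prop}\label{prop:boxcount}
For each base $Y$ and each $R\geq1$, the limit
\[
\mu_Y(R)=\lim_{B\to\infty}B^{-\alpha}\cN_Y(B,R)
\]
exists. As $R\to\infty$, it increases to $\nu_Y\fc_Y$.
\end{prop}

\begin{proof}
Write $W=W_Y$, and abbreviate $\theta(f_Y+w)$ and $h_p(f_Y+w)$ to $\theta(w)$ and $h_p(w)$. For $2\le M\le\infty$, let $E_M$ be the set of points
\[
(w_\infty,(w_p)_{p})\in W(\R)\times\prod_{p\le M}W(\Z_p)^{\mathrm{prim}}
\]
such that every $f_Y+w_p$ is nonsingular and
\[
|w_\infty|\le R,\qquad\theta(w_\infty)\prod_{p\le M}h_p(w_p)\le1 .
\]

Let $M$ be finite. The set $E_M$ is bounded, and its boundary has measure zero. Indeed, $h_p$ is locally constant off a closed null set by Propositions \ref{prop:local}(2) and \ref{prop:slice}(3), and the positive level sets of $\theta$ and $|\cdot|$ are null by homogeneity. Give each point $(T^{-1}*w,(w)_{p\le M})$ with $w\in W(\Z)$ the mass $T^{-k}=B^{-\alpha}$. As $B\to\infty$, these measures converge to Haar measure, as one sees by counting lattice points in a box and a residue class. So the number $\cN_Y(B,R,M)$ of these points that lie in $E_M$ satisfies
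\begin{equation}\label{eq:truncated}
\cN_Y(B,R,M)=(\vol(E_M)+o(1))B^\alpha .
\end{equation}

We now compare $\cN_Y(B,R,M)$ with $\cN_Y(B,R)$. By \eqref{eq:scaling} we have $\theta(T^{-1}*w)=\theta(w)/B$. In view of Proposition \ref{prop:local}(3), a vector counted by only one of the two functions has $|w|\le RT$, has $f_Y+w$ nonsingular, and is of one of the following two kinds.

The first possibility is that $w=p*w'$ with $w'\in W(\Z)$ and $p>M$. Here $w'\neq0$, since $f_Y$ is singular, and so $p\le RT$. The number of such $w$ is
\[
\ll_Y\sum_{M<p\le RT}(RT/p)^k\ll_{R}B^\alpha M^{1-k}.
\]
The second possibility is that $w$ is primitive and $h_p(w)<1$ for some $p>M$. By Proposition \ref{prop:local}, the hypersurface represented by $w$ then has height at most $\theta(w)M^{-1/n}\ll_{Y,R}BM^{-1/n}$. By Theorem \ref{thm:cusp}(1) and Lemma \ref{lem:general}(1), the number of such $w$ is $O_{Y,R}(B^\alpha M^{-\alpha/n})$ once $B$ is large in terms of $M$.

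Let $M\to\infty$, and regard the indicator function of $E_M$ as a function on $W(\R)\times\prod_pW(\Z_p)$. It converges almost everywhere to that of $E_\infty$, so $\vol(E_M)\to\vol(E_\infty)$ by dominated convergence. Together with \eqref{eq:truncated} and the two estimates above, this shows that $\mu_Y(R)$ exists and equals $\vol(E_\infty)$.

Finally, \eqref{eq:scaling} and \eqref{eq:T} give $\vol\{\theta\le z\}=z^\alpha\vol\{\theta\le1\}$ in $W(\R)$ for $z>0$. By Tonelli's theorem and monotone convergence, $\vol(E_\infty)$ increases to $\nu_Y\fc_Y$ as $R\to\infty$.
\end{proof}

The next lemma moves the forms provided by Theorem \ref{thm:cusp}(2) into finitely many such boxes.

\begin{lem}\label{lem:transfer}
For each $R\geq1$ there are a finite set $\cF$ of bases and a number $R'\geq1$ with the following property. Suppose that $T>R$ and that $X$ has an integral equation satisfying \eqref{eq:reduced}. Then $X$ has a rational star point with base $Y\in\cF$, and all primitive vectors $w$ in the corresponding $L_Y$-orbit satisfy $|w|\le R'T$.
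\end{lem}

\begin{proof}
Let $f$ be such an equation. Its coefficients of negative weight are integers of absolute value less than $1$, so they vanish and $P_0$ is a star point. Its part of weight zero has integer coefficients bounded by $R$, so it lies in a finite set. For each possibility, fix a rational scaling and block diagonal substitution that turns it into the appropriate $f_Y$. This takes $f$ to $f_Y+v$, where $v\in V_+(\Q)$ has bounded denominators and $|v|\ll T$. Here and below the bounds depend only on $R$.

Now apply the projection $V_+\to W_Y$ of Proposition \ref{prop:slice}(1), followed by one of finitely many coset representatives of $\Q_{>0}$ in $L_Y$. These maps are $\Gm$-equivariant and polynomial over $\Q$. So every $\Q_{>0}$-orbit inside the $L_Y$-orbit contains a vector $w'$ with $|w'|\ll T$ such that $m*w'$ is integral for some bounded positive integer $m$. The primitive vector $w$ in this $\Q_{>0}$-orbit has $|w|\le|m*w'|\ll T$.
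\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems \ref{thm:main-body} and \ref{thm:main}]
Let $\cN_Y^{\mathrm{gen}}(B)$ be the number of hypersurfaces of height at most $B$ that are represented by a general vector of $W_Y$. Only $O_{Y,R}(T^{k-1})=o(B^\alpha)$ of the vectors counted by $\cN_Y(B,R)$ fail to be general. Lemma \ref{lem:general}(2) therefore gives $\nu_Y\cN_Y^{\mathrm{gen}}(B)\geq\cN_Y(B,R)-o(B^\alpha)$. Letting $B\to\infty$ and then $R\to\infty$ in Proposition \ref{prop:boxcount}, we obtain
\begin{equation}\label{eq:lower}
\liminf_{B\to\infty}B^{-\alpha}\cN_Y^{\mathrm{gen}}(B)\geq\fc_Y .
\end{equation}
The hypersurfaces counted for distinct bases are distinct. Hence $\liminf B^{-\alpha}\cN(B)\geq\fc$, and $\fc$ is finite by Theorem \ref{thm:cusp}(1).

For the upper bound, fix $R\geq1$ and let $\cF$ and $R'$ be as in Lemma \ref{lem:transfer}. Every hypersurface of height at most $B$ has an equation in $\Sigma(B)$, and distinct hypersurfaces give distinct $\Gamma$-orbits. By Theorem \ref{thm:cusp}(2), Lemma \ref{lem:transfer} applies for large $B$ to all but $O(B^\alpha R^{-\delta_0})$ of these hypersurfaces. Of those to which it applies, $o(B^\alpha)$ are represented by a vector that is not general. Each of the others contributes $\nu_Y$ vectors to $\cN_Y(B,R')$ for some $Y\in\cF$. Thus
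\[
\limsup_{B\to\infty}B^{-\alpha}\cN(B)\le\sum_{Y\in\cF}\frac{\mu_Y(R')}{\nu_Y}+O(R^{-\delta_0})\le\fc+O(R^{-\delta_0}).
\]
Letting $R\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:star}]
For (1), we may assume that $T\geq2$. Apply Theorem \ref{thm:cusp}(2) with $R=T/2$. An integral form satisfying \eqref{eq:reduced} then has no terms of negative weight. So all but $O(B^\alpha T^{-\delta_0})$ of the hypersurfaces have a rational star point.

For (2), the lower bound is \eqref{eq:lower}. A hypersurface with a rational star point of base $Y$ is not counted by $\cN_{Y'}^{\mathrm{gen}}(B)$ for any $Y'\neq Y$. By Theorem \ref{thm:main-body} and \eqref{eq:lower}, the number of such hypersurfaces is at most $(\fc-\sum_{Y'\neq Y}\fc_{Y'}+o(1))B^\alpha=(\fc_Y+o(1))B^\alpha$.

Part (3) follows from Theorem \ref{thm:cusp}(3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
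The first assertion of (1) follows from Theorems \ref{thm:main} and \ref{thm:star}(1). A cubic with a rational star point has an equation $x_n(x_1^2+x_1l)+G$, where $l$ and $G$ are forms in $x_2,\dots,x_n$ of degrees $1$ and $3$. It is preserved by the involution $x_1\mapsto-x_1-l$.

In (2), the upper bound is Theorem \ref{thm:cusp}(1) and the lower bound follows from Theorem \ref{thm:main}. Part (3) follows from Theorem \ref{thm:main} and the bound $|\Delta|\ll\theta^D$ of Lemma \ref{lem:compact}.
\end{proof}

\begin{rmk}
For plane cubics one has $\kappa=0$, so the strict inequality in \eqref{eq:rays} fails. This is why they are excluded, and it is consistent with the exponent $N=10$ found in \cite{BS2}.
\end{rmk}

\end{document}
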